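\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\oR}{\overline R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{\|#1\|_{*}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\title{Sampling the Sherrington--Kirkpatrick Model in an External Field\\ up to the de Almeida--Thouless Line}
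\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of sampling from the Sherrington--Kirkpatrick Gibbs measure in a uniform external field $h>0$. We prove that, at every inverse temperature $\beta$ satisfying the strict de Almeida--Thouless condition, simulated annealing with Glauber updates reaches any prescribed inverse-polynomial total variation error in polynomial time. This covers the replica symmetric phase apart from its boundary. Earlier samplers required zero field, or $\beta\le 1/2+\eps$, or a field sufficiently large in terms of $\beta$. The main estimate is that all polynomials of bounded degree decorrelate in polynomial time under the equilibrium dynamics. We prove it by integrating out the couplings of a few cavity spins and expanding in the overlap between the two ends of a trajectory.
\end{abstract}

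\tableofcontents

\section{Introduction}

Let $\Sigma_N=\{-1,1\}^N$. We consider the Sherrington--Kirkpatrick (SK) Hamiltonian
\begin{equation}\label{eq:H}
H_N(x)=\frac1{\sqrt N}\sum_{1\le i<j\le N}J_{ij}x_ix_j,\qquad J_{ij}\stackrel{\rm iid}{\sim}\mathcal N(0,1),
\end{equation}
and its Gibbs measure at inverse temperature $\beta\ge0$ in a uniform field $h>0$,
\[
\mu_\beta(x)\propto\exp\Big\{\beta H_N(x)+h\sum_{i=1}^Nx_i\Big\}.
\]
The overlap of two configurations is $R(x,x')=\la x,x'\ra/N$. Given the couplings $J$, we want to produce in polynomial time a configuration whose law is close to $\mu_\beta$ in total variation.

Let $Z$ be a standard Gaussian, and let $q=q(\beta,h)$ be the unique solution of $q=\E\tanh^2(h+\beta\sqrt qZ)$. Our only assumption is the strict de Almeida--Thouless (AT) condition
\begin{equation}\label{eq:AT}
\alpha(\beta,h):=\beta^2\,\E\sech^4(h+\beta\sqrt qZ)<1 .
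\end{equation}
De Almeida and Thouless \cite{AT78} predicted that the model is replica symmetric exactly when $\alpha\le1$. Necessity was proved by Toninelli \cite{Ton02}, and sufficiency recently by Lopatto \cite{Lop26}. The region \eqref{eq:AT} contains all $\beta\le1$, and it extends to arbitrarily low temperature as $h$ grows. The dynamical theory of Sompolinsky and Zippelius \cite{SZ82} predicts fast relaxation in equilibrium throughout this region. It is therefore natural to expect efficient sampling up to the line $\alpha=1$. To our knowledge this has remained open for $h\ne0$, for every algorithm.

Our first result, Theorem~\ref{thm:decay}, shows that under \eqref{eq:AT} every polynomial of bounded degree decorrelates in polynomial time along the stationary Glauber dynamics. Theorem~\ref{thm:sample} deduces that simulated annealing, with a linear schedule and one update per temperature, samples from $\mu_\beta$ to any inverse-polynomial accuracy.

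\subsection{Related work}

One line of work bounds the mixing time of Glauber dynamics at high temperature. The range $\beta<1/4$ of \cite{BB19,EKZ22} was enlarged in \cite{AKV24}. Wang \cite{Wan26} reached $\beta<1/2$, uniformly over external fields, and Boban, Li and Oveis Gharan \cite{BLO26} reached $\beta\le1/2+\eps$. At zero field, the range $\beta<1$ was first covered in normalized Wasserstein distance \cite{AMS22,Cel24}. It is now covered in total variation by Lee, Sandhu and Shi \cite{LSS26}, by Du, Huang, Mohanty and Rajaraman \cite{DHMR26}, and by Hou, Liu and Yu \cite{HLY26}. The last two papers analyze simulated annealing through weak Poincar\'e inequalities, as in \cite{HMRW25}.

The closest result at low temperature is due to Bandeira, El Alaoui and R\"odder \cite{BAR26}. They show that, for every $\beta$, Glauber dynamics mixes in polynomial time once the field is large enough, and they note that their method does not appear to reach the AT line. A basic difficulty at $h\neq0$ is that the annealed and quenched free energies differ. The planted model commonly used at zero field is then no longer contiguous to \eqref{eq:H}.

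Our expansion in overlaps is related to the work of Huang, Montanari and Pham \cite{HMP26} on the magnetization of spherical spin glasses. They single out one coordinate, condition on part of the disorder, and integrate over the rest. After discarding replicas that are not nearly orthogonal, the result can be expanded in the overlaps to any polynomial accuracy. We use a similar expansion for the two ends of a Glauber trajectory in place of independent replicas. We use none of the theorems of \cite{HMP26}.

Several other ingredients have earlier sources. The equilibrium estimates of Section~\ref{sec:static} rest on Talagrand's work \cite{Tal1,Tal2} and on the scalar inequality behind \cite{Lop26}; see also \cite{JT17}. Induction on the number of spins was used to bound spectral gaps at high temperature in \cite{ABXY24}. The recursion in Section~\ref{sec:coarse} is a dense analogue of non-reconstruction on trees. On sparse graphs, that property was related to relaxation in \cite{MS06} and to sampling in \cite{GZ26}. Lemma~\ref{lem:decomp} is an elementary relative of the decompositions in \cite{Eld18,Aus19}, and the resolvent form of Section~\ref{sec:fine} is classical \cite{KV86}.

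\section{Main Results}

For a positive probability measure $\mu$ on $\Sigma_n$, set
\[
\cL f=\sum_{i=1}^n\big(f-\mu(f\mid x_{-i})\big),\qquad P_t=e^{-t\cL}.
\]
Thus $P_t$ is the semigroup of the Glauber dynamics in which each spin is resampled at rate one. A single \emph{Glauber update} resamples one uniformly chosen spin, and has kernel $I-\cL/n$. We write $x_S=\prod_{i\in S}x_i$.

Throughout the paper we fix $h>0$ and $\beta_*>0$ with $\alpha(\beta_*,h)<1$.

\begin{thm}\label{thm:decay}
For every integer $d\ge1$ and every $a>0$ there is $K$ such that, for all large $N$, all $\beta\in[0,\beta_*]$ and all $t\ge N^K$, the Glauber semigroup of $\mu_\beta$ satisfies
\[
\E\sum_{|S|\le d}\Var_{\mu_\beta}(P_tx_S)\le N^{-a}.
\]
\end{thm}

Simulated annealing with $L$ steps is the following algorithm. Draw $X^{(0)}$ from the product measure obtained at $\beta=0$. For $\ell=1,\dots,L$, obtain $X^{(\ell)}$ from $X^{(\ell-1)}$ by one Glauber update for $\mu_{\beta_*\ell/L}$. Let $\mu^{\rm alg}_L$ be the law of $X^{(L)}$ given $J$. Our main result is the following consequence of Theorem~\ref{thm:decay}.

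\begin{thm}\label{thm:sample}
For every $a>0$ there is $K=K(\beta_*,h,a)$ such that, for all large $N$ and all $L\ge N^K$,
\[
\E\, d_{\rm TV}\big(\mu^{\rm alg}_L,\mu_{\beta_*}\big)\le N^{-a}.
\]
\end{thm}

\begin{rmk}[Scope]
Each update takes $O(N)$ arithmetic operations. By Markov's inequality, the error is at most $N^{-a/2}$ with probability at least $1-N^{-a/2}$ over $J$. Negative fields are covered by symmetry. We do not optimize $K$, and our bound on it diverges at the AT line. We also do not prove that Glauber dynamics at a fixed temperature mixes rapidly from every initial state up to that line. This stronger question, discussed in \cite{BAR26}, is not settled here.
\end{rmk}

All estimates below hold for $N$ large, uniformly in $\beta\in[0,\beta_*]$. Constants $C$ depend on $(\beta_*,h)$ and on the parameters shown as subscripts. A quantity is \emph{negligible} if it is $O(N^{-a})$ for every $a$. Norms $|\cdot|$ of vectors and tensors are Euclidean.

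\subsection{Overview of the proof}

Time correlations of monomials are moments of the overlap between $X_0$ and $X_t$, so we regard these two configurations as replicas. Their joint law depends on the disorder in a complicated way, which prevents a direct integration. However, a function that varies slowly under the dynamics of $n+k$ spins also varies slowly under the dynamics of the first $n$ spins; see Lemma~\ref{lem:slow}. The smaller dynamics does not involve the couplings of the $k$ cavity spins. We can therefore integrate over these couplings, at the price of a change of time scale.

We first use $k\asymp\log N$ cavity spins to show that the centered replicas $X_0-m$ and $X_t-m$ are nearly orthogonal, where $m$ is the magnetization; see Lemma~\ref{lem:coarse}. Suppose that their overlap is at most $u$ at one time scale. We split the law of the dynamics into sub-Gaussian pieces. On each piece the cavity spins behave like independent signs seen through Gaussian noise (Lemmas~\ref{lem:decomp} and~\ref{lem:pure}). At a polynomially longer time the overlap is then at most about $\theta u$, where $\theta<1$ by the AT condition. Finitely many steps make it smaller than any given constant.

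Near-orthogonality allows us to expand in the overlap, now with $k$ bounded. This gives a recursion for the slowly relaxing parts of the tensors $(x-m)^{\otimes p}$; see Lemma~\ref{lem:step}. Its leading coefficient is exactly $\alpha(\beta,h)$, except in the direction of $m$, which we treat by averaging over the cavity spins. Each step gains a constant factor and multiplies the time by a constant. After $O(\log N)$ steps we obtain Theorem~\ref{thm:decay}. Applying that theorem to the energy gives Theorem~\ref{thm:sample}.

\section{Equilibrium estimates}\label{sec:static}

Let $y=h+\beta\sqrt qZ$. Given $y$, let $s\in\{-1,1\}$ have mean $\tanh y$, and let $Z'$ be an independent standard Gaussian. Define
\begin{equation}\label{eq:Gamma}
y_\tau=y+\tau s+\sqrt\tau Z',\qquad \Gamma(\tau)=\E\tanh^2y_\tau,\qquad
\lambda=\beta^2\E\big[\sech^4y-2\tanh^2y\,\sech^2y\big].
\end{equation}
The inequality $\Gamma(\beta^2u)\le q+u$ is the analytic core of \cite{Lop26}, and the division into two cases below should be credited to that work. We include a proof because we need a uniform strict version.

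\begin{lem}\label{lem:scalar}
The function $q$ is positive and smooth in $\beta^2$. There is $\theta\in(0,1)$ such that, for all $\beta\in[0,\beta_*]$ and $u\in[0,1]$,
\[
\lambda\le\alpha(\beta,h)\le\theta,\qquad \Gamma(\beta^2u)\le q+\theta u .
\]
\end{lem}

\begin{proof}
For $v\ge0$ put $f(v)=\E\tanh^2y$ and $f_4(v)=\E\sech^4y$, where for now $y=h+\sqrt vZ$. Gaussian integration by parts gives
\begin{align*}
vf'(v)&=\E[(y-h)\tanh y\,\sech^2y],\\
(f-vf_4)'(v)&=-2\E[\sech^2y\,\tanh y\,(\tanh y-y\sech^2y)]-2h\E[\sech^4y\,\tanh y].
\end{align*}
We have $\tanh y\,(\tanh y-y\sech^2y)>0$ for $y\ne0$. Since $h>0$, an odd function of $y$ that is nonnegative on $[0,\infty)$ has nonnegative mean. Hence $vf'<f$, and $f-vf_4$ is decreasing. With $v=\beta^2q$, the equation for $q$ reads $\beta^2=v/f(v)$ and $q=f(v)$. So $v$ is a smooth increasing function of $\beta^2$. Condition \eqref{eq:AT} is equivalent to $f(v)-vf_4(v)>0$, and therefore it holds for every $\beta\le\beta_*$.

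From now on $v=\beta^2q$. The definition of $y_\tau$ gives
\begin{equation}\label{eq:htransform}
\E F(y_\tau)=e^{-\tau/2}\,\E\frac{(F\cosh)(y+\sqrt\tau Z')}{\cosh y},\qquad
\frac{d}{d\tau}\E F(y_\tau)=\E\big[(\tfrac12F''+F'\tanh)(y_\tau)\big].
\end{equation}
In particular $\Gamma(0)=q$, $\Gamma'(\tau)=\E\sech^4y_\tau$, and $\Gamma''(\tau)=\E[4\sech^4y_\tau-6\sech^6y_\tau]$. By continuity and compactness, it suffices to prove $\beta^2\Gamma'(\tau)<1$ for each $\beta\in(0,\beta_*]$ and $\tau\ge0$.

Suppose first that $h\ge v$. Then $1-q\le\E\sech^2(v+\sqrt vZ)$. The right side is the minimum mean square error for a uniform sign observed at signal-to-noise ratio $v$. It is at most $1/(1+v)$, the error of the best linear estimator. Hence $\beta^2(1-q)=v(1-q)/q\le1$. As $\Gamma$ is increasing, $\beta^2\Gamma'(\tau)<\beta^2(1-\Gamma(\tau))\le1$.

Suppose next that $h<v$. By \eqref{eq:htransform}, the even part of the density of $y_\tau$ is $\rho_\tau(w)\cosh w$, where $\rho_\tau$ is a multiple of a Gaussian convolution of
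\[
w\mapsto e^{-w^2/(2v)}\cosh(hw/v)/\cosh w .
\]
This function is even and nonincreasing on $[0,\infty)$, and so is $\rho_\tau$. The function $4\sech^3w-6\sech^5w$ is negative for $|w|<w_0$ and positive for $|w|>w_0$, for some $w_0$. Its integral is $2\pi-9\pi/4<0$. Thus $\Gamma''(\tau)\le\rho_\tau(w_0)(2\pi-9\pi/4)\le0$, and $\beta^2\Gamma'(\tau)\le\alpha(\beta,h)<1$.
\end{proof}

We use the following theorem of Talagrand. For $q'\in[q,1]$ and $0<\gamma\le1$, define the one-step bound
\[
\Phi(\gamma,q')=\log2+\frac{\beta^2}4(1-q')^2-\frac{\beta^2\gamma}4(q'^2-q^2)+\frac1\gamma\E\log\E_{Z'}\cosh^\gamma\big(y+\beta\sqrt{q'-q}\,Z'\big).
\]

\begin{thm}[{\cite[Theorem 13.7.1]{Tal2}}]\label{thm:tal}
Let $\beta,h>0$. Suppose that \eqref{eq:AT} holds and that $\partial_\gamma\Phi(1,q')<0$ for every $q'\in(q,1]$. Then there is $K=K(\beta,h)$ such that $\E\mu_\beta^{\otimes2}\big(e^{N(R-q)^2/K}\big)\le2$ for all $N$.
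\end{thm}

Differentiating $\Phi$ and applying \eqref{eq:htransform} to $F=\log\cosh$, we find
\[
\partial_\gamma\Phi(1,q')=\frac{\beta^2}2\int_q^{q'}\big(\Gamma(\beta^2(u-q))-u\big)\,du .
\]
So, by Lemma~\ref{lem:scalar}, Theorem~\ref{thm:tal} applies at each $\beta\in(0,\beta_*]$. The next lemma makes its consequence for moments uniform in $\beta$, using the cavity calculation of \cite[Sections 1.6 and 1.8]{Tal1}.

\begin{lem}\label{lem:moments}
For every even $r\ge2$, we have $\E\mu_\beta^{\otimes2}\big((R-q)^r\big)\le C_rN^{-r/2}$.
\end{lem}

\begin{proof}
With probability at least $1-e^{-N}$ we have $\max|H_N|\le CN$. On this event $\mu_\beta^{\otimes2}\le e^{4C|\beta-\beta_0|N}\mu_{\beta_0}^{\otimes2}$. Apply Theorem~\ref{thm:tal} at $\beta_0>0$, or Hoeffding's inequality at $\beta_0=0$, and cover $[0,\beta_*]$ by finitely many intervals. We obtain, for each $\delta>0$,
\begin{equation}\label{eq:statictail}
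\sup_{\beta\le\beta_*}\E\mu_\beta^{\otimes2}(|R-q|>\delta)\le e^{-c(\delta)N}.
\end{equation}

Let $\epsilon_i$ be the last spin of replica $i$, and put $\Delta_{ij}=R_{ij}-\epsilon_i\epsilon_j/N-q$. Multiply the couplings of the last spin by $\sqrt t$ and add $\beta\sqrt{(1-t)q}\,Z$ to its field. Write $\nu_t$ for the resulting Gibbs average, averaged over the disorder, and put $\nu=\nu_1$. For a function $f$ of $l$ replicas, Gaussian integration by parts gives \cite[Section 1.6]{Tal1}
\[
\frac{d}{dt}\nu_t(f)=\beta^2\nu_t\Big(f\Big[\sum_{i<j\le l}\epsilon_i\epsilon_j\Delta_{ij}-l\sum_{i\le l}\epsilon_i\epsilon_{l+1}\Delta_{i,l+1}+\frac{l(l+1)}2\epsilon_{l+1}\epsilon_{l+2}\Delta_{l+1,l+2}\Big]\Big).
\]
In particular $\nu_t(f)\le C_l\nu(f)$ for $f\ge0$.

Take $f=(\epsilon_i\epsilon_j-q)\Delta_{12}^{r-1}$ with $(i,j)=(1,2),(1,3),(3,4)$. Then $\nu_0(f)=0$. By H\"older's inequality, the second derivative of $\nu_t(f)$ is $O(\nu|\Delta_{12}|^{r+1})$. The same bound holds for the first derivative of $\nu_t(\Delta_{12}^{r-1}\Delta_{i'j'})$. Let $U$ be the vector of the three numbers $\nu\big((R_{ij}-q)(R_{12}-q)^{r-1}\big)$. Symmetry between the sites and Taylor expansion at $t=0$ give
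\begin{equation}\label{eq:linear}
|(I-\beta^2\mathsf B)U|\le C_r\big(\nu|R_{12}-q|^{r+1}+N^{-1}\nu|R_{12}-q|^{r-2}+N^{-(r-1)}\big).
\end{equation}
Here, with $b_2=1-q^2$, $b_1=q-q^2$ and $b_0=\E\tanh^4y-q^2$,
\[
\mathsf B=\begin{pmatrix}b_2&-4b_1&3b_0\\ b_1&b_2-2b_1-3b_0&6b_0-3b_1\\ b_0&4b_1-8b_0&b_2-8b_1+10b_0\end{pmatrix}.
\]
The vectors $(1,-2,1)$ and $(1,-4,3)$ are left eigenvectors of $\beta^2\mathsf B$, with eigenvalues $\alpha$ and $\lambda$. The trace shows that the third eigenvalue is $\lambda$. By Lemma~\ref{lem:scalar}, $(I-\beta^2\mathsf B)^{-1}$ is uniformly bounded. Hence the first entry $U_1=\nu((R_{12}-q)^r)$ satisfies, by \eqref{eq:statictail} and \eqref{eq:linear},
\[
U_1\le C_r\big(\delta U_1+e^{-c(\delta)N}+N^{-1}U_1^{1-2/r}+N^{-r/2}\big).
\]
Choosing $\delta$ small proves the claim.
\end{proof}

For $N-\log^2N\le n\le N$, \emph{system $n$} consists of the first $n$ spins, with the same couplings $\beta J_{ij}/\sqrt N$ and the same field $h$. Let $\mu$ be its Gibbs measure and $m=\mu(x)$ its magnetization. Overlaps are always normalized by $N$. Define
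\[
q_n=\frac{|m|^2}N,\qquad \chi(x)=\frac{x-m}{\sqrt N},\qquad A(x)=\frac{\la\chi(x),m\ra}{\sqrt N},\qquad \oR(x,x')=\la\chi(x),\chi(x')\ra .
\]
Then $|\chi|\le2$, $|A|\le2$, and $R(x,x')=q_n+A(x)+A(x')+\oR(x,x')$. System $n$ is an SK model at inverse temperature $\beta\sqrt{n/N}$. Since $q_n$ and $q_n+A(x)$ are conditional averages of $R$, Lemmas~\ref{lem:scalar} and~\ref{lem:moments} imply, for even $r$,
\begin{equation}\label{eq:staticmoments}
\E\big[(q_n-q)^r+\mu(A^r)+\mu^{\otimes2}(\oR^r)\big]\le C_rN^{-r/2}.
\end{equation}
By Markov's inequality, there is a deterministic negligible sequence $\iota_N$ such that, with probability at least $1-\iota_N$,
\[
|q_n-q|\le N^{-1/3},\qquad \mu(|A|>N^{-1/3})+\mu^{\otimes2}(|\oR|>N^{-1/3})\le\iota_N .
\]
In that case we call system $n$ \emph{regular}. Note that $q_n$ is then bounded away from zero.

\section{Estimates for cavity measures}\label{sec:cavity}

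Let $(X_t)$ be the stationary Glauber dynamics of system $n$. The main technical estimate of this section and the next is the following. The probability is over both the disorder and the dynamics.

\begin{lem}[Trajectories become nearly orthogonal]\label{lem:coarse}
For all $\delta,a>0$ there is $K$ such that, for $N-a\log N\le n\le N$ and $t\ge N^K$,
\[
\PP\big(|\oR(X_0,X_t)|>\delta\big)\le N^{-a}.
\]
\end{lem}

We prepare for its proof with four lemmas on the effect of adding $k$ spins, where $1\le k=O(\log N)$ and $n+k\le N$. Objects attached to system $n+k$ carry a superscript $+$. Its configurations are written $(x,s)\in\Sigma_n\times\Sigma_k$. The \emph{cavity couplings} are those that involve at least one of the last $k$ spins. We write $\E_z$ for the expectation over them with system $n$ fixed, and $\|\cdot\|_p$ for the corresponding $L^p$ norm. Put
\[
z_j=(J_{i,n+j})_{i\le n},\qquad y_j=h+\frac{\beta\la z_j,m\ra}{\sqrt N},\qquad \bar s_j=\tanh y_j .
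\]
Let $\pi^0$ be the product measure on $\Sigma_k$ with means $\bar s_j$, and let
\[
\pi(s)\propto\pi^0(s)\exp\Big\{\frac\beta{\sqrt N}\sum_{j<j'}J_{n+j,n+j'}s_js_{j'}\Big\}.
\]
Define
\[
D^\circ(x,s)=\exp\Big\{\beta\sum_{j=1}^ks_j\la z_j,\chi(x)\ra-\frac{k\beta^2}2|\chi(x)|^2\Big\},\qquad D=e^{-k\beta^2A}D^\circ .
\]
Since $|\chi(x)|^2/2+A(x)$ does not depend on $x$, we have the exact identity
\begin{equation}\label{eq:cavity}
\mu^+=\frac{D\,\nu}W,\qquad \nu=\mu\otimes\pi,\qquad W=\nu(D).
\end{equation}
For each $(x,s)$ we have $\|D(x,s)^{\pm1}\|_p\le e^{C_pk}$.

Gaussian hypercontractivity \cite[Chapter 5]{Jan97} states that $\|F\|_p^2\le\sum_j(p-1)^j\|F_j\|_2^2$ for $p\ge2$, where $F_j$ is the component of $F$ in the $j$th Wiener chaos. By Minkowski's inequality it also holds for vector-valued $F$. Consequently, for fixed $s$ and any vectors $f(x)$ that depend only on system $n$,
\begin{equation}\label{eq:hyper}
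\Big\|\sum_xf(x)\big(D^\circ(x,s)-1\big)\Big\|_p^2\le\sum_{x,x'}\la f(x),f(x')\ra\big(e^{(p-1)k\beta^2\oR(x,x')}-1\big).
\end{equation}

\begin{lem}[The cavity weight averages to one]\label{lem:good}
Let $\cG$ be the event that systems $n$ and $n+k$ are regular and that, for all $s$,
\[
|\mu(D(\cdot,s))-1|\le N^{-1/10},\qquad |\mu(\chi D(\cdot,s))|\le N^{-1/10},\qquad |\pi(s)/\pi^0(s)-1|\le N^{-1/10}.
\]
Then $\PP(\cG^c)$ is negligible. On $\cG$ we have $|W-1|\le N^{-1/10}$.
\end{lem}

\begin{proof}
Suppose that system $n$ is regular, and take $f(x)=\mu(x)e^{-k\beta^2A(x)}(1,\chi(x))$. Then $\sum_xf(x)=(1,0)+O(kN^{-1/3})$. For fixed $p$, the right side of \eqref{eq:hyper} is at most $C_pkN^{-1/3}+e^{C_pk}\iota_N\le N^{-1/4}$. So the first two bounds fail for a given $s$ with probability $O_p(N^{-p/40})$. There are $N^{O(1)}$ values of $s$, and $p$ is arbitrary. The third bound holds whenever the couplings between cavity spins are at most $\log N$ in absolute value.
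\end{proof}

The Dirichlet form of a measure $\rho$ on a cube is
\[
\cE_\rho(f,g)=\rho(f\cL g)=\sum_ec_\rho(e)\nabla_ef\,\nabla_eg,\qquad c_\rho(\{\omega,\omega'\})=\frac{\rho(\omega)\rho(\omega')}{\rho(\omega)+\rho(\omega')},
\]
where $e$ runs over the edges and $\nabla_e$ is the difference along $e$. We write $\cE_\rho(g)=\cE_\rho(g,g)$. Let $D_e$ be the smaller of the values of $D$ at the ends of an edge $e$ of $\Sigma_{n+k}$. By \eqref{eq:cavity},
\begin{equation}\label{eq:edges}
\sum_ec_\nu(e)D_e(\nabla_eg)^2\le W\cE_{\mu^+}(g),\qquad \sum_e\frac{c_\nu(e)}{D_e}\le N\nu(1/D).
\end{equation}
We use $\bE$ for expectations over spins with all the disorder fixed.

\begin{lem}[Slow functions stay slow]\label{lem:slow}
Let $g(x,s)$ depend arbitrarily on the disorder, with $|g|\le1$ and $\cE_{\mu^+}(g)\le1/T$. Let $t\ge0$. Draw $(x,s)\sim\nu$, then $x'\sim P_t(x,\cdot)$ using the dynamics of system $n$, and independently $s'\sim\pi$. Then
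\[
\E_z\Big[\one_\cG\,\bE\big[D(x,s)\,|g(x,s)-g(x',s')|\big]\Big]\le e^{Ck}(1+t)^{1/2}(N/T)^{1/4}.
\]
\end{lem}

\begin{proof}
Work on $\cG$. By Cauchy--Schwarz and \eqref{eq:edges},
\[
\cE_\nu(g)\le2\sum_ec_\nu(e)|\nabla_eg|\le2\big(WN\nu(1/D)/T\big)^{1/2}.
\]
Since $1-e^{-tu}\le tu$, we have $\bE(g(x,s)-g(x',s))^2\le2t\cE_\nu(g)$. The measure $\pi$ is within a bounded factor of a product measure, so it satisfies a Poincar\'e inequality with an absolute constant. Hence $\bE(g(x',s)-g(x',s'))^2\le C\cE_\nu(g)$. The inner expectation in the statement is therefore at most
\[
C(1+t)^{1/2}\nu(D^2)^{1/2}\big(N\nu(1/D)/T\big)^{1/4}.
\]
Finally, $\E_z\nu(D^2)$ and $\E_z\nu(1/D)$ are at most $e^{Ck}$, as one sees by bounding each $\pi(s)$ by one.
\end{proof}

Given a vector-valued function $\phi$ on $\Sigma_n$, call a probability measure $\rho$ \emph{$\Lambda$-pure} if its mean $b=\rho(\phi)$ satisfies
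\begin{equation}\label{eq:pure}
\rho\big(e^{\la v,\phi-b\ra}\big)\le e^{|v|^2/(2\Lambda)}\qquad\text{for all }v.
\end{equation}

\begin{lem}[Decomposition into pure measures]\label{lem:decomp}
Let $|\phi|\le1$ and $\Lambda>0$. Every measure $\rho_*$ on $\Sigma_n$ of mass at most one is the sum of a measure of mass at most $e^{-\Lambda}$ and a finite nonnegative combination of $\Lambda$-pure probability measures $\rho_i$ with $\rho_i\le e^{3\Lambda}\rho_*$.
\end{lem}

\begin{proof}
Let $\rho$ be a probability measure, and let $b$ maximize $\log\rho(e^{\Lambda\la b,\phi\ra})-\Lambda|b|^2/2$. Put $\rho_b\propto e^{\Lambda\la b,\phi\ra}\rho$. Stationarity gives $b=\rho_b(\phi)$, so $|b|\le1$ and $\rho_b\le e^{2\Lambda}\rho$. Comparing the objective at $b$ and at $b+v/\Lambda$ gives \eqref{eq:pure} for $\rho_b$.

Start from $\rho_*$. While the remaining measure has mass $w>e^{-\Lambda}$, let $\rho$ be its normalization and subtract $we^{-2\Lambda}\rho_b$. The remainder stays nonnegative, and $\rho_b\le e^{3\Lambda}\rho_*$. The mass is multiplied by $1-e^{-2\Lambda}$ at each step, so the procedure stops.
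\end{proof}

We take $\phi=\chi^\perp$, the projection of $\chi$ orthogonal to $m$. This is also the projection of $x/\sqrt N$, so $|\chi^\perp|\le1$. For a probability measure $\rho$ depending only on system $n$ and an even integer $r$, put $D_\rho(s)=\rho(D(\cdot,s))$ and
\[
I(\rho)=\E_z\sum_{s,\tilde s}\frac{\pi^0(s)D_\rho(s)\,\pi^0(\tilde s)D_\rho(\tilde s)}{\pi^0(D_\rho)}\Big(\frac{\la s,\tilde s\ra}k\Big)^r .
\]
We always have $I(\rho)\le\E_z\pi^0(D_\rho)\le e^{C_0k}$, with $C_0=1+2\beta_*^2$.

\begin{lem}[Cavity spins over a pure measure]\label{lem:pure}
Fix $\eps\in(0,1)$ and let $\Lambda\ge16\beta_*^4k/\eps^2$. Suppose that system $n$ is regular, and that $\rho$ is $\Lambda$-pure with mean $b$ and supported on $\{|A|\le N^{-1/3}\}$. Then
\[
I(\rho)\le2\big(q+\theta|b|^2+2\eps\big)^r+2e^{-\eps^2k/16}.
\]
\end{lem}

\begin{proof}
Put $D^b(s)=\exp\{\beta\sum_js_j\la z_j,b\ra-k\beta^2|b|^2/2\}$. Let $\QQ$ be the law of $(z,s)$ with density $\pi^0(s)D^b(s)$ relative to the Gaussian measure on $z=(z_j)_{j\le k}$. It is a probability measure, because $b\perp m$ and $\pi^0$ depends only on the components of the $z_j$ along $m$. Under $\QQ$, let $\tilde s$ be a conditionally independent copy of $s$ given $z$.

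The triples $(z_j,s_j,\tilde s_j)$ are i.i.d.\ under $\QQ$. The conditional mean of $s_j$ given $z$ is the hyperbolic tangent of $y_j+\beta\la z_j,b\ra$. This argument has the law of $y_\tau$ in \eqref{eq:Gamma}, with $\tau=\beta^2|b|^2$ and with $q_n$ in place of $q$. So $s_j\tilde s_j$ has the nonnegative mean $\Gamma(\beta^2|b|^2)+o(1)$. By Lemma~\ref{lem:scalar} and Hoeffding's inequality, the event $\mathcal A=\{|\la s,\tilde s\ra|/k>q+\theta|b|^2+2\eps\}$ satisfies $\QQ(\mathcal A)\le2e^{-\eps^2k/2}$.

Let $\Upsilon=D_\rho(s)/D^b(s)$, let $\tilde\Upsilon$ be the same ratio at $\tilde s$, and put $\bar\Upsilon=\E_\QQ[\Upsilon\mid z]$. Then
\begin{equation}\label{eq:Irho}
I(\rho)=\E_\QQ\Big[\frac{\Upsilon\tilde\Upsilon}{\bar\Upsilon}\Big(\frac{\la s,\tilde s\ra}k\Big)^r\Big].
\end{equation}
To bound the moments of $\Upsilon$, let $\zeta_j=\la z_j,m\ra/|m|$. On the support of $\rho$,
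\[
D(x,s)\le\exp\Big\{CN^{-1/3}\sum_j(1+|\zeta_j|)\Big\}\exp\Big\{\beta\sum_js_j\la z_j,\chi^\perp(x)\ra-\frac{k\beta^2}2|\chi^\perp(x)|^2\Big\}.
\]
The first factor has second moment at most $2$. Integrating first over the components of the $z_j$ orthogonal to $m$, we get $\E_\QQ\Upsilon\le2$ and
\[
\E_\QQ\Upsilon^2\le2\rho^{\otimes2}\Big(e^{k\beta^2\la\chi^\perp(x)-b,\,\chi^\perp(x')-b\ra}\Big)\le2e^{2\beta^4k^2/\Lambda}\le2e^{\eps^2k/8},
\]
where we used \eqref{eq:pure}. H\"older's inequality gives $\E_\QQ[\Upsilon^{4/3}\mid z]\le\bar\Upsilon^{2/3}\E_\QQ[\Upsilon^2\mid z]^{1/3}$. Hence $\E_\QQ(\Upsilon\tilde\Upsilon/\bar\Upsilon)^{4/3}\le(\E_\QQ\Upsilon^2)^{2/3}$. The contribution of $\mathcal A$ to \eqref{eq:Irho} is thus at most $\QQ(\mathcal A)^{1/4}(\E_\QQ\Upsilon^2)^{1/2}\le2e^{-\eps^2k/16}$. On $\mathcal A^c$ we use $\E_\QQ[\Upsilon\tilde\Upsilon/\bar\Upsilon]=\E_\QQ\Upsilon\le2$.
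\end{proof}

\section{Proof of Lemma \ref{lem:coarse}}\label{sec:coarse}

Let $\sP(u)$ be the following statement: for every $a$ there is $K$ such that $\PP(\oR(X_0,X_t)>u)\le N^{-a}$ whenever $N-a\log N\le n\le N$ and $t\ge N^K$. The statement $\sP(4)$ is trivial. We will show that
\begin{equation}\label{eq:implication}
\sP(u)\ \Longrightarrow\ \sP(\theta u+5\eps)\qquad\text{for all }u\in(0,4],\ \eps\in(0,1/2).
\end{equation}
Finitely many iterations with a small $\eps$ then give $\sP(u)$ for every $u>0$.

Assume $\sP(u)$ and fix $a$. Put $\bar u=q+\theta u+3\eps\in[\eps,8]$. Let $r$ be the smallest even integer with $(1+\eps/8)^{-r}\le N^{-a-1}$, and set
\[
k=\lceil16r\eps^{-2}\log(1/\eps)\rceil,\qquad \Lambda=(16\beta_*^4\eps^{-2}+C_0+1)k .
\]
All three numbers are $O(\log N)$, and $e^{C_0k-\Lambda}\le e^{-\eps^2k/16}\le\eps^r$. We prove the desired bound for system $n+k$, where $N-a\log N\le n+k\le N$. By $\sP(u)$, there is $t_0=N^{K'}$ such that system $n$ satisfies
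\begin{equation}\label{eq:hyp}
\PP(\oR(X_0,X_{2t_0})>u)\le e^{-8\Lambda}.
\end{equation}

\medskip\noindent{\bf Reduction to the cavity spins.}
The sites are exchangeable once we average over the disorder. By Jensen's inequality, the $r$th moment of the overlap is at most that of the overlap on the last $k$ sites, normalized by $k$. By reversibility,
\begin{equation}\label{eq:exch}
\E R(X_0^+,X_{2t}^+)^r\le\operatorname*{avg}_F\E\,\mu^+\big((P_t^+F)^2\big),
\end{equation}
where the average is over the $k^r$ monomials $F=s_{j_1}\cdots s_{j_r}$.

\medskip\noindent{\bf Comparison with system $n$.}
Fix $F$ and put $g=P^+_{2t}F$. By the spectral theorem, $\cE_{\mu^+}(g)\le1/t$ and
\[
\mu^+\big((P_t^+F)^2\big)=\mu^+(Fg)\le\mu^+(2Fg-g^2).
\]
Draw $(x,s)\sim\mu^+$, then $x'\sim P_{t_0}(x,\cdot)$, and independently $s'\sim\pi$. Let $g'=g(x',s')$. Then $2Fg-g^2\le2Fg'-g'^2+4|g-g'|$, and $\bE[2Fg'-g'^2]\le\bE\big(\bE[F\mid x']\big)^2$. By \eqref{eq:cavity} and Lemmas~\ref{lem:good} and~\ref{lem:slow},
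\begin{equation}\label{eq:compare}
\E\,\mu^+\big((P_t^+F)^2\big)\le\E\Big[\one_\cG\,\bE\big(\bE[F\mid x']\big)^2\Big]+\eps^r
\end{equation}
for all $t\ge N^K$, if $K$ is large enough. Here we used that $e^{Ck}$, $t_0$ and $\eps^{-r}$ are polynomial in $N$.

\medskip\noindent{\bf Integration over the cavity couplings.}
Fix a regular realization of system $n$, and put $\rho_{x'}=P_{t_0}(x',\cdot)$. By reversibility, the law of $(x',x,s)$ is $\mu(x')\rho_{x'}(x)\pi(s)D(x,s)/W$. Write each $\rho_{x'}$ as a mixture $\sum_iw_{x',i}\rho_{x',i}$ that does not depend on the cavity couplings. Conditioning on the label $i$ as well as on $x'$ can only increase the second moment in \eqref{eq:compare}. On $\cG$ we may replace $\pi$ by $\pi^0$ and $W$ by $1$, losing a factor of at most $2$. Therefore
\begin{equation}\label{eq:mixture}
\operatorname*{avg}_F\E_z\Big[\one_\cG\,\bE\big(\bE[F\mid x']\big)^2\Big]\le2\sum_{x'}\mu(x')\sum_iw_{x',i}I(\rho_{x',i}).
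\end{equation}

Call $x'$ good if $\rho_{x'}^{\otimes2}(\oR>u)\le e^{-7\Lambda}$ and $\rho_{x'}(|A|>N^{-1/3})\le e^{-\Lambda}$, and bad otherwise. By \eqref{eq:hyp}, \eqref{eq:staticmoments} and Markov's inequality, $\E\mu(\text{bad})\le2e^{-\Lambda}$. For bad $x'$ we use the trivial mixture and the bound $I\le e^{C_0k}$.

For good $x'$, apply Lemma~\ref{lem:decomp} to the restriction of $\rho_{x'}$ to $\{|A|\le N^{-1/3}\}$. The mass not covered by pure measures is at most $2e^{-\Lambda}$, and we bound its contribution in the same way. Each pure measure $\rho$ satisfies $\rho\le e^{3\Lambda}\rho_{x'}$. On its support, $\la\chi^\perp(x),\chi^\perp(\tilde x)\ra=\oR(x,\tilde x)+O(N^{-2/3})$. So its mean $b$ satisfies
\[
|b|^2=\rho^{\otimes2}\big(\la\chi^\perp(x),\chi^\perp(\tilde x)\ra\big)\le u+O(N^{-2/3})+e^{6\Lambda}e^{-7\Lambda}\le u+\eps .
\]
Lemma~\ref{lem:pure} gives $I(\rho)\le4\bar u^r$. The left side of \eqref{eq:mixture} is therefore at most $C\bar u^r+2e^{C_0k}\mu(\text{bad})$.

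Combining this with \eqref{eq:exch} and \eqref{eq:compare}, we get $\E R(X_0^+,X_{2t}^+)^r\le C\bar u^r$. By Markov's inequality, $\PP(R(X_0^+,X_{2t}^+)>\bar u+\eps)\le CN^{-a-1}$. By \eqref{eq:staticmoments}, $\oR^+\le R-q+\eps$ outside an event of negligible probability. This proves \eqref{eq:implication}.

\medskip\noindent{\bf The lower tail.}
For every integer $l\ge1$ we have $\E\oR(X_0,X_t)^l=\E\mu\big(|P_{t/2}\chi^{\otimes l}|^2\big)\ge0$. For odd $l$ this implies
\[
\delta^l\,\PP(\oR<-\delta)\le(\delta/2)^l+4^l\,\PP(\oR>\delta/2).
\]
Take $l=2\lceil a\log N\rceil+1$ and apply $\sP(\delta/2)$ with a large exponent. This completes the proof. \qed

\section{Decay of correlations: Proofs of Theorems \ref{thm:decay} and \ref{thm:sample}}\label{sec:fine}

For a vector-valued function $F$ on system $n$ and $T>0$, define
\[
\mathsf U F=(1+T\cL)^{-1}(F-\mu(F)),\qquad V_T(F)=\mu\big(\la F-\mu(F),\mathsf UF\ra\big).
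\]
The square root of $V_T$ is a seminorm that vanishes on constants. Since $e^{-2u}\le1/(1+u)$, we have $\Var_\mu(P_TF)\le V_T(F)$ for scalar $F$. If $\tau$ is an independent exponential time of mean $T$, then
\begin{equation}\label{eq:exptime}
V_T(F)=\bE\la F(X_0),F(X_\tau)\ra-|\mu(F)|^2 .
\end{equation}
We study the quantities
\[
v_p(n,T)=\E V_T(\chi^{\otimes p}),\qquad w_p(n,T)=\E V_T(A\chi^{\otimes(p-1)}).
\]
Note that $v_0=0$ and $w_p\le v_p\le4^p$.

\begin{lem}\label{lem:step}
There is $B=B(\beta_*,h)>0$ such that, for each $\eps>0$, there are constants $k,M,C_1\ge1$ with the following property. For all $r$ and $a$ there is $K$ such that, for $1\le p\le r$, $N-a\log N\le n\le N-k$ and $T\ge N^K$,
\begin{align*}
v_p(n+k,MT)&\le(\theta+\eps)v_p+Bw_p+C_1\cR_p^2+N^{-a},\\
w_p(n+k,MT)&\le\eps v_p+C_1\cR_p^2+N^{-a}.
\end{align*}
On the right, all quantities are evaluated at $(n,T)$, and
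\[
\cR_p=\sum_{j\ge1}\frac{C_1^j}{\sqrt{j!}}\big(\sqrt{v_{p+j}}+N^{-1/11}\sqrt{v_j}\big).
\]
\end{lem}

We first show how this lemma implies Theorem~\ref{thm:decay}.

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Put $\theta_1=(1+\theta)/2$, $\theta_2=(1+\theta_1)/2$ and $\kappa=B/\theta_1$. Apply Lemma~\ref{lem:step} with $\eps=(\theta_1-\theta)/(1+\kappa)$. Then the part of the recursion that is linear in $(v_p,w_p)$ multiplies $v_p+\kappa w_p$ by at most $\theta_1$. Let $r\ge d$ be even, and let $\Theta\ge1$ be a constant to be chosen. Define
\[
\cU(n,T)=\max_{1\le p\le r}\Theta^p\big(v_p(n,T)+\kappa w_p(n,T)\big).
\]
Let $j_*=\lceil r\log N/\log(1/\theta_2)\rceil$, and fix $a_0\ge r$ with $kj_*\le a_0\log N$. Below, $n\ge N-a_0\log N$ and $T\ge N^K$, with $K$ large.

By Lemma~\ref{lem:coarse} and the bound $\PP(\tau<N^{K'})\le N^{K'}/T$, we have $\PP(|\oR(X_0,X_\tau)|>1/\Theta)\le2N^{-r}$. By \eqref{eq:exptime} and \eqref{eq:staticmoments}, $\E\oR(X_0,X_\tau)^r\le v_r+C_rN^{-r/2}$. Hence, for $p>r$,
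\[
v_p\le\E|\oR(X_0,X_\tau)|^p\le\Theta^{r-p}\big(v_r+C_rN^{-r/2}\big)+2\cdot4^pN^{-r}.
\]
So $v_p\le\Theta^{-p}\cU+C_r4^pN^{-r/2}$ for every $p\ge1$. It follows that, for $p\le r$,
\[
\Theta^p\cR_p^2\le C\big(\Theta^{-1}+\Theta^rN^{-2/11}\big)\cU+C_{r,\Theta}N^{-r/2},
\]
where $C$ depends only on $C_1$. Choose $\Theta$ large. Lemma~\ref{lem:step}, with exponent $a_0$, then yields
\[
\cU(n+k,MT)\le\theta_2\,\cU(n,T)+C_rN^{-r/2}.
\]
Iterate $j_*$ times, starting from $n=N-kj_*$ and $T=N^K$, where $\cU\le C_r$. At the polynomial time $T_*=M^{j_*}N^K$ we obtain $\cU(N,T_*)\le C_rN^{-r/2}$.

Since $x_i=m_i+\sqrt N\chi_i$, every monomial with $|S|\le d$ satisfies
\[
\Var_\mu(P_{T_*}x_S)\le V_{T_*}(x_S)\le C_dN^d\sum_{p\le d}V_{T_*}(\chi^{\otimes p}).
\]
Sum over $S$ and take $r>2a+4d$. The result extends to $t\ge T_*$ because $\Var_\mu(P_tx_S)$ is nonincreasing in $t$.
\end{proof}

To prove Lemma~\ref{lem:step}, we need a comparison between systems $n+k$ and $n$ whose error is proportional to the quantity being estimated. From now on $k$ is bounded. We have $V_T(F)=\sum_\omega|\ell_\omega(F)|^2$, where $\omega$ runs over the vertices and edges of $\Sigma_n$ and
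\[
\ell_x(F)=\sqrt{\mu(x)}\,\mathsf UF(x),\qquad \ell_e(F)=\sqrt{Tc_\mu(e)}\,\nabla_e\mathsf UF .
\]
These linear functionals do not depend on the cavity couplings. For a function $G(x)$ that may depend on all the disorder, define the seminorm
\[
\nn{G}=\Big(\E\sum_\omega\|\one_\cG\,\ell_\omega(G)\|_4^2\Big)^{1/2}.
\]
It satisfies $\E[\one_\cG V_T(G)]\le\nn{G}^2$. Applying to the values of $G$ a random linear map, of norm at most $b$ on $\cG$, multiplies $\nn{G}$ by at most $b$.

\begin{lem}\label{lem:resolvent}
For all $k$ and $\eta\in(0,1)$ there is $M\ge1$ with the following property. For all $r$ and $a$ there is $K$ such that the bound below holds for $N-a\log N\le n\le N-k$ and $T\ge N^K$. Let $F(x,s)$ depend on the disorder and take values in a Euclidean space of dimension at most $N^r$. Suppose that $|F|\le N$ and $\mu^+(F)=0$, and put $G(x)=\pi\big(F(x,\cdot)D(x,\cdot)\big)$. Then
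\[
\E V^+_{MT}(F)\le(1+\eta)\E[\one_\cG V_T(G)]+\eta\nn{G}^2+N^{-a}.
\]
\end{lem}

\begin{proof}
The complement of $\cG$ contributes a negligible amount, so we work on $\cG$. Let $t_0=N^{K'}$, with $K'$ to be chosen, and put $\tilde D=P_{t_0}\pi(D)$, a positive function of $x$.

Consider first one coordinate of $F$. Let $g=(1+MT\cL^+)^{-1}F$ and $\bar g=\pi(g)$. Then $|g|\le N$, $\cE_{\mu^+}(g)\le N^2/T$, and
\[
WV^+_{MT}(F)=2\nu(FDg)-\nu(Dg^2)-MTW\cE_{\mu^+}(g).
\]
Apply Lemma~\ref{lem:slow} to $g/N$, once with $t=0$ and once with $t=t_0$. With $(x',s')$ as in the second application, reversibility gives $\bE[D(x,s)g(x',s')^2]=\mu(\tilde D\,\pi(g^2))\ge\mu(\tilde D\bar g^2)$. Hence
\[
2\nu(FDg)-\nu(Dg^2)\le2\mu(G\bar g)-\mu(\tilde D\bar g^2)+\mathrm{err},\qquad \E[\one_\cG\,\mathrm{err}]\le C_kN^2t_0^{1/2}(N/T)^{1/4}.
\]
Since $\mu(G)=W\mu^+(F)=0$, we have $G=\mathsf UG+T\cL\mathsf UG$. Thus $\mu(G\bar g)=\mu(\bar g\,\mathsf UG)+T\cE_\mu(\mathsf UG,\bar g)$. We bound the two terms by completing squares. First,
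\[
2\mu(\bar g\,\mathsf UG)-\mu(\tilde D\bar g^2)\le\sum_x\ell_x(G)^2/\tilde D(x).
\]
Second, an edge $e$ of $\Sigma_n$ and a point $s$ determine an edge $(e,s)$ of $\Sigma_{n+k}$, with $c_\nu(e,s)=\pi(s)c_\mu(e)$. So \eqref{eq:edges} gives
\[
2T\cE_\mu(\mathsf UG,\bar g)-MTW\cE_{\mu^+}(g)\le\frac1M\sum_e\ell_e(G)^2\sum_s\frac{\pi(s)}{D_{(e,s)}}.
\]
Summing over the coordinates, we obtain for the vector-valued $F$
\begin{equation}\label{eq:pathwise}
WV^+_{MT}(F)\le V_T(G)+\sum_x|\ell_x(G)|^2\Big|\frac1{\tilde D(x)}-1\Big|+\frac1M\sum_e|\ell_e(G)|^2\sum_s\frac1{D_{(e,s)}}+\mathrm{err}',
\end{equation}
where $\E[\one_\cG\,\mathrm{err}']\le C_kN^{r+2}t_0^{1/2}(N/T)^{1/4}$.

By Cauchy--Schwarz in $\E_z$, the sum over edges contributes at most $(C_k/M)\nn{G}^2$ to the expectation. For the sum over vertices, put $\rho_x=P_{t_0}(x,\cdot)$. Jensen's inequality gives $\|1/\tilde D(x)\|_4\le C_k$. By \eqref{eq:hyper} with $f=\rho_xe^{-k\beta^2A}$,
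\[
\|1/\tilde D(x)-1\|_2\le C_k\|\tilde D(x)-1\|_4\le C_k\big(\rho_x^{\otimes2}(|\oR|)^{1/2}+\rho_x(|A|)\big).
\]
For $\delta\in(0,1)$, call $x$ bad if $\rho_x^{\otimes2}(|\oR|)>2\delta$ or $\rho_x(|A|)>2\delta$. The other vertices contribute at most $C_k\sqrt\delta\,\nn{G}^2$. The resolvent is a Markov operator, so $\|\mathsf UG(x)\|_4\le C_kN$ for every $x$. The bad vertices therefore contribute at most $C_kN^2\E\mu(\text{bad})$.

Choose $M$ and $\delta$ so that $C_k(1/M+\sqrt\delta)\le\eta/2$. By Lemma~\ref{lem:coarse} and \eqref{eq:staticmoments}, we can choose $K'$ so that $\E\mu(\text{bad})\le N^{-a-3}$. Finally choose $K$ large, and divide \eqref{eq:pathwise} by $W=1+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
We choose $k$ and $\eta$ at the end, and take $M$ from Lemma~\ref{lem:resolvent}.

\medskip\noindent{\bf Symmetry.}
Define
\[
F_1=(s_1-m^+_{n+1})(\chi^+)^{\otimes(p-1)},\qquad
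F_2=\Big(\frac1k\sum_{j=1}^km^+_{n+j}(s_j-m^+_{n+j})-\lambda A^+\Big)(\chi^+)^{\otimes(p-1)} .
\]
The slice of $(\chi^+)^{\otimes p}$ with first index $n+1$ is $F_1/\sqrt N$. The average of $F_2$ over all choices of $k$ cavity sites among the $n+k$ sites is $\big(\frac N{n+k}-\lambda\big)A^+(\chi^+)^{\otimes(p-1)}$. Exchangeability, convexity and $\lambda\le\theta$ give
\begin{equation}\label{eq:symmetry}
v_p(n+k,MT)\le\E V^+_{MT}(F_1),\qquad w_p(n+k,MT)\le(1-\theta)^{-2}\,\E V^+_{MT}(F_2).
\end{equation}
We will apply Lemma~\ref{lem:resolvent} to $F_i-\mu^+(F_i)$. Write $G_i=\pi\big((F_i-\mu^+(F_i))D\big)$.

\medskip\noindent{\bf Expansion of the cavity weight.}
For fixed $s$, the vector $Y=k^{-1/2}\sum_js_jz_j$ is standard Gaussian. In terms of Hermite tensors,
\[
D^\circ=\sum_{j\ge0}\frac{(\beta\sqrt k)^j}{j!}\la\mathrm{He}_j(Y),\chi^{\otimes j}\ra .
\]
Multiplying by the power series of $e^{-k\beta^2A}$ gives $D=\sum_{j\ge0}D^{(j)}$, where $D^{(j)}$ is a linear function of $\chi^{\otimes j}$, and
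\[
D^{(0)}=1,\qquad D^{(1)}=\beta\sum_js_j\la z_j,\chi\ra-k\beta^2A .
\]
If $\Xi$ is a tensor that depends only on system $n$, its contraction with $\mathrm{He}_j(Y)$ has $L^4$ norm at most $3^{j/2}\sqrt{j!}\,|\Xi|$, by hypercontractivity. Each factor $A$ is a contraction with $m/\sqrt N$, which has norm at most one. Taking $\Xi=\ell_\omega(\chi^{\otimes(l+j)})$ and summing over $\omega$, we get, for all $j,l\ge0$,
\begin{equation}\label{eq:chaos}
\nn{D^{(j)}(\cdot,s)\chi^{\otimes l}}\le\frac{C_k^j}{\sqrt{j!}}\sqrt{v_{l+j}} .
\end{equation}
The constant does not depend on $l$.

\medskip\noindent{\bf Small terms.}
Call a function of $(x,s)$ \emph{small} if, on $\cG$, it equals $\sum_{l\le r}B_l(s)\chi(x)^{\otimes l}$ for random linear maps $B_l(s)$ of norm at most $C_{k,r}N^{-1/10}$. By \eqref{eq:chaos}, and because $v_0=0$, every small function $F$ satisfies
\begin{equation}\label{eq:small}
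\nn{\pi(FD)}\le N^{-1/11}\sum_{j\ge1}\frac{C_k^j}{\sqrt{j!}}\sqrt{v_j},
\end{equation}
after increasing $C_k$.

Regard $\mathbb R^n$ as a subspace of $\mathbb R^{n+k}$. By \eqref{eq:cavity} and the definition of $\cG$, on that event
\[
|m^+-m|/\sqrt N\le C_kN^{-1/10},\qquad |m^+_{n+j}-\bar s_j|\le CN^{-1/10}.
\]
Thus $\chi^+(x,s)=\chi(x)+b(s)$ with $|b(s)|\le C_kN^{-1/10}$, and $A^+-A$ is small. The constants $\mu^+(F_i)$ are small as well. They vanish when $p=1$. For $p\ge2$, regularity of system $n+k$ gives
\[
|\mu^+(F_i)|^2\le C(\mu^+)^{\otimes2}\big(|\oR^+|^{p-1}\big)\le C_rN^{-1/3}.
\]
Replacing $\pi$ by $\pi^0$ also produces only small terms. Hence, up to terms bounded by \eqref{eq:small},
\[
G_1=\pi^0\big((s_1-\bar s_1)D\big)\chi^{\otimes(p-1)},\qquad
G_2=\pi^0\Big(\Big(\frac1k\sum_j\bar s_j(s_j-\bar s_j)-\lambda A\Big)D\Big)\chi^{\otimes(p-1)} .
\]

\medskip\noindent{\bf Leading terms.}
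We have $\pi^0(s_j-\bar s_j)=0$ and $\pi^0\big((s_j-\bar s_j)D^{(1)}\big)=\beta(1-\bar s_j^2)\la z_j,\chi\ra$. So the terms of degree $p-1$ in $\chi$ vanish. The terms of degree $p$ are $G_i^0=\la\xi_i,\chi\ra\chi^{\otimes(p-1)}$, where
\[
\xi_1=\beta(1-\bar s_1^2)z_1,\qquad \xi_2=\frac\beta k\sum_{j=1}^k\bar s_j(1-\bar s_j^2)z_j-\lambda\frac m{\sqrt N}.
\]
By \eqref{eq:chaos} and \eqref{eq:small}, if $C_1$ is large in terms of $k$, then
\begin{equation}\label{eq:remainder}
\nn{G_i-G_i^0}\le\cR_p,\qquad \nn{G_i^0}^2\le C_kv_p .
\end{equation}

The value of $\E_zV_T(G_i^0)$ is a linear and monotone function of the matrix $\E_z\xi_i\xi_i^{\mathsf T}$. Suppose that system $n$ is regular. Since $\bar s_1$ depends only on the component of $z_1$ along $m$,
\[
\E_z\xi_1\xi_1^{\mathsf T}\preceq(\alpha+o(1))I+\frac{\beta^2}{q_n}\frac{mm^{\mathsf T}}N .
\]
Gaussian integration by parts and \eqref{eq:Gamma} give
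\[
\E_z\big[\beta\bar s_j(1-\bar s_j^2)z_j\big]=(\lambda+o(1))\frac m{\sqrt N}.
\]
So $|\E_z\xi_2|=o(1)$. The summands of $\xi_2$ are independent, whence $\E_z\xi_2\xi_2^{\mathsf T}\preceq(\beta^2/k+o(1))I$. With $B=8\beta_*^2/\min_{\beta\le\beta_*}q$, we conclude that
\begin{equation}\label{eq:leading}
\E[\one_\cG V_T(G_1^0)]\le(\theta+o(1))v_p+\tfrac14Bw_p,\qquad \E[\one_\cG V_T(G_2^0)]\le(\beta_*^2/k+o(1))v_p .
\end{equation}

Lemma~\ref{lem:resolvent}, used with exponent $a+1$, and \eqref{eq:remainder} imply
\[
\E V^+_{MT}(F_i)\le(1+\eta)^2\E[\one_\cG V_T(G_i^0)]+2\eta C_kv_p+C_\eta\cR_p^2+N^{-a-1}.
\]
Choose $k$ so that $8\beta_*^2/k\le\eps(1-\theta)^2$. Then choose $\eta$ small in terms of $k$ and $\eps$, and increase $C_1$ if necessary. None of these choices depends on $r$ or $a$. The lemma follows from \eqref{eq:symmetry} and \eqref{eq:leading}.
\end{proof}

It remains to analyze the annealing chain.

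\begin{proof}[Proof of Theorem \ref{thm:sample}]
Write $\mu^\ell=\mu_{\beta_*\ell/L}$, and let $\sK_\ell$ be the kernel of one Glauber update for $\mu^\ell$. Since $\mu^\ell\sK_\ell=\mu^\ell$,
\begin{equation}\label{eq:telescope}
\mu_L^{\rm alg}-\mu^L=\sum_{\ell=1}^L(\mu^{\ell-1}-\mu^\ell)\sK_\ell\sK_{\ell+1}\cdots\sK_L .
\end{equation}
Put $\Delta=\beta_*\max|H_N|/L$, and suppose first that $\Delta\le1$. Then, uniformly in $x$,
\[
\frac{\mu^{\ell-1}(x)}{\mu^\ell(x)}=1-\frac{\beta_*}L\big(H_N(x)-\mu^\ell(H_N)\big)+O(\Delta^2).
\]
In particular $\|\mu^{\ell-1}-\mu^\ell\|_{\ell^1}\le C\Delta$. Corresponding rows of $\sK_{\ell+i}$ and $\sK_\ell$ differ by at most $Ci\Delta$ in $\ell^1$.

Fix an integer $t\ge1$. The last $t$ terms of \eqref{eq:telescope} have total norm at most $Ct\Delta$. In each other term, replace the first $t$ kernels by $\sK_\ell^t$, at a cost of $Ct^2\Delta^2$. The later kernels are contractions in $\ell^1$. By reversibility and Cauchy--Schwarz,
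\begin{equation}\label{eq:anneal}
d_{\rm TV}(\mu_L^{\rm alg},\mu^L)\le\frac{\beta_*}L\sum_{\ell=1}^L\Var_{\mu^\ell}(\sK_\ell^tH_N)^{1/2}+C\big(Lt^2\Delta^2+t\Delta\big).
\end{equation}
This bound is trivially true when $\Del{}ta>1$.

The spectrum of $\cL$ lies in $[0,N]$, and $0\le1-u/N\le e^{-u/N}$ on this interval. Hence
\[
\Var_{\mu^\ell}(\sK_\ell^tH_N)\le\Var_{\mu^\ell}(P_{t/N}H_N)\le\Big(\frac1N\sum_{i<j}J_{ij}^2\Big)\sum_{i<j}\Var_{\mu^\ell}(P_{t/N}x_ix_j).
\]
By Theorem~\ref{thm:decay} with $d=2$ and Cauchy--Schwarz, there is a polynomial $t=t(N)$ for which the first term of \eqref{eq:anneal} has expectation at most $N^{-a}/2$, whatever the value of $L$. Since $\E\max|H_N|^2\le CN^2$, the second term has expectation at most $Ct^2N^2/L$. This is at most $N^{-a}/2$ for $L\ge N^K$ with $K$ large.
\end{proof}

\end{document}
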